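\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amssymb,hyperref}
\newtheorem{ithm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\F}{\mathbb F}\newcommand{\T}{\mathbb T}
\newcommand{\Qbar}{\overline{\Q}}\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}\newcommand{\cG}{\mathcal G}
\newcommand{\vol}{\widehat{\mathrm{vol}}}
\newcommand{\pair}[1]{\langle #1\rangle}

\title{Rational points on Cartan modular curves: congruences with CM curves and polynomial bounds}
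\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that if a non-CM elliptic curve over a number field of degree $d$ has the same mod $p$ Galois representation as a CM elliptic curve, then $p$ is bounded by a polynomial in $d$. It follows that, over any number field, the Cartan modular curves of large prime level have only special points, and that Serre's uniformity conjecture holds for semistable curves over any number field with a real place. The proof is unconditional and is independent of the recent work on Vojta's conjecture. It plays Kolyvagin's theorem against a new orthogonality estimate for algebraic points of arbitrary degree on $X(p)$.
\end{abstract}
\maketitle

\section{Introduction}

In 1972, Serre \cite{Ser72} asked whether, for each number field $K$, the representation
\[\rho_{E,p}\colon \Gal_K\longrightarrow \GL_2(\F_p)\]
is surjective for all non-CM elliptic curves $E/K$ once $p$ exceeds a constant depending only on $K$. This is the finiteness statement underlying Mazur's Program B \cite{Maz77a}. Derickx, Hashimoto, Najman and Shnidman \cite{DHNS} observe that over $\Q$ it is equivalent to a parameterization of all adelic images by finitely many modular curves.

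The classical methods break down when $\rho_{E,p}$ looks like the representation of a CM curve. The corresponding twist of $X(p)$ then has a rational point, so there is no local obstruction. The relevant root numbers are $-1$, so one does not expect the rank zero quotients that Mazur's method \cite{Maz78} needs. This paper treats that situation.

\subsection{Congruences with CM curves}
Our main result is the CM case of the Frey--Mazur conjecture over all number fields, with a bound polynomial in the degree.

\begin{ithm}\label{thm:main}
There are absolute constants $C$ and $N$ with the following property. Let $E$ and $E_0$ be elliptic curves over a number field $K$ of degree $d$, and suppose that $E_0$ has CM over $\Qbar$. If $E[p]\simeq E_0[p]$ as $\Gal_K$-modules for a prime $p>Cd^N$, then $E$ has CM over $\Qbar$.
\end{ithm}

\subsection{Cartan curves and uniformity}
A point of a modular curve is \emph{special} if it is a cusp or a CM point.

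\begin{ithm}\label{thm:cartan}
For every number field $K$ there is a constant $C(K)$ such that all $K$-rational points of $X_{\rm ns}(p)$ and $X_{\rm sp}(p)$ are special when $p>C(K)$.
\end{ithm}

\begin{ithm}\label{thm:semistable}
Let $S$ be a finite set of primes of a number field $K$, and let $E/K$ be a non-CM elliptic curve that is semistable outside $S$. For $p>C(K,S)$, either $\rho_{E,p}$ is surjective or $E$ has a $K$-rational $p$-isogeny.

Suppose that $K$ contains the Hilbert class field of no imaginary quadratic field, as is the case when $K$ has a real place. Then $\rho_{E,p}$ is surjective for $p>C(K,S)$, and the index of the adelic image of $E$ is bounded in terms of $K$ and $S$.
\end{ithm}

\subsection{Discussion}
A congruence gives two points $P$ and $Q$ of $X(p)$, with $Q$ a CM point, on which $\Gal_K$ acts in the same way. The period theorem shows that $j(P)$ has height at least $p^{1.33}$. Decompose $Q$ and a twisted trace of $P$ according to newforms and ring class characters. By Kolyvagin's theorem the two are proportional in almost every component where $Q$ is non-zero. This forces $P$ to correlate with the Hecke translates of $Q$.

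We then prove that no non-CM point of such large height does so, whatever its degree (Theorem \ref{thm:orth}). The proof uses Vojta's auxiliary divisors \cite{Voj}, with a Hecke operator in place of the diagonal. Normally that method needs two points of large height, and $Q$ is small. We compensate by applying it to all the $\PSL_2(\F_p)$-translates of $(P,Q)$ at once.

Our method does not settle the case of the \emph{normalizer} of a non-split Cartan subgroup, even over $\Q$. There the quadratic field cut out by the Cartan subgroup can be too large to carry a CM point of small degree. We have not computed $N$, and $C$ is ineffective because we use Siegel's theorem on class numbers.

\subsection{Relation to recent work}
Over $\Q$, the semistable case of Serre's question is due to Mazur \cite{Maz78}, and the split Cartan case to Bilu, Parent and Rebolledo \cite{BP,BPR}. Darmon and Merel \cite{DM} studied the non-split case for curves with an additional isogeny. Over number fields, Larson and Vaintrob \cite{LV} classified the characters that can occur in $\rho_{E,p}$, and Florit \cite{Flo} proved that $X_{\rm ns}(p)(K)$ is empty for large $p$ over certain fields $K$. Those arguments do not separate CM curves from curves congruent to them.

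There have been three developments this month. OpenAI has released a preprint on Vojta's conjecture and the Bombieri--Lang conjecture \cite{OAI}. Turcas \cite{Tur} has shown that the Bombieri--Lang conjecture implies Serre's uniformity conjecture with an ineffective bound depending only on $d$. Taken together, these two preprints imply Theorems \ref{thm:cartan} and \ref{thm:semistable}, and they imply Theorem \ref{thm:main} with an unspecified function of $d$ in place of $Cd^N$. Finally, Alp\"oge has announced a bound $O(d^4)$ in Serre's problem, which would contain Theorem \ref{thm:main}. According to \cite[\S1.4]{Tur}, that announcement omits the proofs. We know of no other available proof of a polynomial bound in Theorem \ref{thm:main}, and we use none of these three works.

Several ideas are borrowed. Comparing an upper bound for the height with a transcendence estimate is the strategy of \cite{BP}. Using symmetries to make a small point serve in a two-point inequality recalls Bombieri's equivariant Thue--Siegel principle \cite{Bom}. Lemma \ref{lem:mumford} is a version of Mumford's inequality \cite{Mum}. The recognition of Hecke curves by commutation in Lemma \ref{lem:nef} is in the spirit of \cite{CU}.

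\subsection{Outline}
Section \ref{sec:def} fixes notation, and Section \ref{sec:heights} estimates heights on $X(p)$ uniformly in $p$. Section \ref{sec:hecke} studies correspondences on $X(p)$. In Section \ref{sec:vojta} we prove the two-point inequality, and in Section \ref{sec:orth} we deduce the orthogonality estimates. The theorems are proved in Sections \ref{sec:proof} and \ref{sec:cor}.

\section{Definitions, conventions and notation}\label{sec:def}

We work along a sequence of primes $p\to\infty$. We write $U\ll V$ if $U\le CV$ for an absolute constant $C$, and $U\lesssim V$ if $U\le p^{o(1)}V$. Heights, arithmetic intersection numbers and sums $\sum_v$ over places are normalized by the degree of the field.

\subsection{The modular curve}
Let $X/\Q$ be the compactified moduli space of pairs $(E,\phi)$, where $\phi\colon\F_p^2\simeq E[p]$ is taken up to scalars, and let $J$ be its Jacobian. The group $\PGL_2(\F_p)$ acts on $X$ over $\Q$. There are two geometric components. Each is a copy of $X(p)$, defined over the quadratic subfield $k_0$ of $\Q(\zeta_p)$. Each is Galois over the $j$-line with group $G=\PSL_2(\F_p)$, of order $D\sim p^3/2$, and has genus $g\sim D/12$.

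For $x\in X(\Qbar)$ put $h(x)=h(j(x))$. Subtracting a cusp on the same component gives a class in $J(\Qbar)\otimes\Q$, which by the Manin--Drinfeld theorem does not depend on the cusp. We denote this class by $x$ as well. Let $\pair{x,y}$ be the N\'eron--Tate pairing, normalized as minus the arithmetic intersection number, and put $|x|^2=\pair{x,x}$.

\subsection{Hecke operators}
The letter $k$ always denotes a positive integer prime to $p$. Let $T_k$ be the correspondence on $X$ given by cyclic $k$-isogenies, and let $\psi(k)$ be its degree. It commutes with $\PGL_2(\F_p)$. It preserves or exchanges the components of $X$ according as $k$ is a square modulo $p$ or not.

Let $\T\subset\End(J)\otimes\R$ be the span of the $T_k$. Then $\T=\R^\Pi$, where $\Pi$ is the set of weight two newforms $\pi$ of level $p$ or $p^2$ and trivial character. Let $V_\pi$ be the representation of $\PGL_2(\F_p)$ on the level $p$ invariants of $\pi$; its dimension is $p-1$, $p$ or $p+1$. We give $\T$ the inner product
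\[(T,T')=\frac1{2g}\tr\big(TT'\mid H^0(X,\Omega^1)\big)=\sum_\pi m_\pi T(\pi)T'(\pi),\qquad m_\pi=\frac{\dim V_\pi}{2g}\asymp p^{-2},\]
with norm $\|\cdot\|$. We have $|T_k(\pi)|\le\psi(k)$, and $|T_k(\pi)|\lesssim\sqrt k$ for $k\le p^4$. For $x,y\in J(\Qbar)\otimes\R$, define $\beta(x,y)\in\T$ by
\[(\beta(x,y),T)=\pair{Tx,y}\qquad\text{for all }T\in\T.\]
For a finitely supported real sequence $u$, with positive and negative parts $u^\pm$, put
\[T_u=\sum u(k)T_k,\qquad |u|_1=\sum|u(k)|\psi(k),\qquad |u|_2^2=\sum u(k)^2\psi(k).\]

\subsection{Line bundles}
We use adelic line bundles in the sense of \cite{Zha95}. On a component of $X$, let $F=D^{-1}j^*\cO(1)$, with the Weil metric. It is nef of degree one, it satisfies $F^2=0$, and its height function is $h/D$.

Let $X_1,X_2$ be components of $X$, possibly equal, and let $T$ be a rational combination of those $T_k$ that map $X_1$ to $X_2$. Pulling back canonically metrized Poincar\'e bundles gives $\cP_T$ on $X_1\times X_2$, with height $\pair{Tx,y}$, and a nef bundle $\Theta_T$ on each $X_i$, with height $|Tx|^2$. We write $\Theta$ for the bundle with height $|x|^2$. Let $F_i$ be the pullback of $F$ from $X_i$ to $X_1\times X_2$. Since $F$ is supported on the cusps, the Faltings--Hriljac formula gives
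\begin{equation}\label{eq:int}
F_iF_j\cP_T=F_iF_jF_l=0,\qquad F_i\,\cP_T^2=-(F\cdot\Theta_T)_{X_i}.
\end{equation}

\subsection{Small CM points}\label{sub:cm}
Let $K_0$ be an imaginary quadratic field. Let $\cO$ be its maximal order, unless $K_0$ is $\Q(i)$ or $\Q(\sqrt{-3})$, in which case $\cO$ is the order of conductor $2$. Thus $\cO^\times=\{\pm1\}$. A \emph{small CM point} is a point $Q=(E_0,\phi_0)$ with $\End(E_0)=\cO$, where the discriminant $\Delta$ of $\cO$ satisfies $|\Delta|\lesssim1$. Then $h(Q)\lesssim1$.

Through $\phi_0$, the group $A=(\cO/p)^\times/\F_p^\times$ is a subgroup of $\PGL_2(\F_p)$ of order $p\pm1$. By the theory of complex multiplication, $\Gal_{K_0}$ acts on the orbit of $Q$ through the ring class group $\cG=\mathrm{Pic}(\Z+p\cO)$, which acts freely. There is an exact sequence $1\to A\to\cG\to\mathrm{Pic}(\cO)\to1$, normalized so that the Galois action of $A$ on this orbit is its geometric action. At all points of the orbit, $\cO$ acts on $\F_p^2$ by the same matrices.

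\section{Heights on $X(p)$}\label{sec:heights}

In this section we work on one component of $X$. Away from $p$ it has a smooth model that is finite over the $j$-line \cite{KM}. Its stable reduction at $p$ is described in \cite{BW,EP}. There are $p+1$ Igusa curves, which lie over the Gauss point and are indexed by the lines in $\F_p^2$. For each supersingular $j$-invariant there is one more curve. It has genus $O(p^2)$, meets each Igusa curve once, and lies over a disc of radius at least $|p|^3$.

\begin{lemma}\label{lem:discs}
There is an absolute constant $C$ such that, for $v$ finite and $t\ne0,1728,\infty$, the cover $j$ splits over the disc $|j-t|_v<|6p|_v^C\min(1,|t|_v,|t-1728|_v)$.
\end{lemma}
\begin{proof}
Consider $E_j\colon y^2=x^3-3j(j-1728)x+2j(j-1728)^2$. If $|t|_v\le1$, choose a change of variables that gives $E_t$ good reduction. On the disc, it gives $E_j$ an equation whose coefficients are within less than $|p|_v^2$ of those of $E_t$. Since $[p]$ has derivative $p$, Hensel's lemma extends each point of $E_t[p]$ over the disc. If $|t|_v>1$, the ratio $q(j)/q(t)$ of Tate parameters has a $p$-th root on the disc.
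\end{proof}

Let $\mu_v$ be the curvature of $F$ at $v$. Let $G_v(x,y)$ be the Green function of $\mu_v$, with a positive logarithmic pole on the diagonal and with $\mu_v$-mean zero. For $x\ne y$,
\begin{equation}\label{eq:green}
\pair{x,y}=\frac{h(x)+h(y)}D-\sum_vG_v(x,y).
\end{equation}
The sum $\sum_{\gamma\in G}G_v(x,\gamma y)$ is the corresponding function on the $j$-line.

\begin{lemma}\label{lem:mumford}
We have $G_v\ge0$ for $v\nmid p\infty$, and $G_v\ge-O(D^{-1}\log p)$ for $v\mid p\infty$. Hence, for distinct $x,y\in X(\Qbar)$,
\[\pair{x,y}\le O\big((h(x)+h(y)+\log p)/D\big).\]
\end{lemma}
\begin{proof}
For $v\nmid p\infty$, $G_v$ is an intersection multiplicity on the smooth model. In general $G_v$ is superharmonic in each variable off the support of $\mu_v$, so it suffices to bound it on that support.

Let $v\mid\infty$. Let $H_t$ be the hyperbolic heat kernel of $\Gamma(p)\backslash\mathbb H$, and let $V\asymp D$ be the area. Both $\mu_v$ and the hyperbolic measure come from the $j$-line, so
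\begin{equation}\label{eq:heat}
G_v(x,y)=2\pi\int_0^\infty\big(H_t(x,y)-V^{-1}\big)\,dt+O\big(D^{-1}\log\log(3+|j(x)|+|j(y)|)\big).
\end{equation}
For $t\ge1$, Selberg's eigenvalue bound shows that the integrand is $O(e^{-3t/16}Y)$, where $Y$ is the larger of the imaginary parts of $x$ and $y$ in the standard fundamental domain. Use this for $t\ge20\log p$, and use $H_t\ge0$ otherwise.

Let $v\mid p$. Then $\mu_v$ is the uniform measure on the Igusa points $\eta_C$ of the Berkovich curve. Let $u_C$ be the modular unit $p^{12}\Delta(p\tau)/\Delta(\tau)$ on $X_0(p)$, evaluated at $(E,\phi(C))$. Exactly $D/(p(p+1))$ cusps retract to each Igusa point. The order of $u_C$ is $p(p-1)$ at those retracting to $\eta_C$, and $1-p$ at the others. So its divisor retracts to $(1-1/p)D(\delta_{\eta_C}-\mu_v)$. On the region $|j|_v\le1$, the function $G_v(\cdot,\eta_C)$ is therefore a constant plus $O(1/D)$ times $\log|u_C|_v$. Both $u_C$ and $p^{12}/u_C$ are integral over $\Z[j]$, so $G_v(\cdot,\eta_C)=O(D^{-1}\log p)$.
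\end{proof}

\begin{lemma}\label{lem:noise}
We have $F\cdot\Theta_T\lesssim\|T\|^2$.
\end{lemma}
\begin{proof}
Represent $F$ by the cusps, which have $\Theta_T$-height zero. At a finite place the curvature of $\Theta_T$ is supported where $|j|\le1$. Hence
\[F\cdot\Theta_T=\frac2D\sum_fT^2(f)\int\log^+|j|\,|f|^2\,dx\,dy,\]
where $f$ runs over an orthonormal eigenbasis of $S_2(\Gamma(p))$, with eigenvalues $T^2(f)$. The density $\sum T^2(f)|f|^2$ is $G$-invariant and there are $D/p$ cusps. So it suffices to show, for each $f$, that
\begin{equation}\label{eq:cusp}
\frac Dp\int_1^\infty\!\!\int_0^p y|f|^2\,dx\,dy\lesssim\int|f|^2\,dx\,dy.
\end{equation}
The space is spanned by the forms $f_0(\tau/p)$, where $f_0$ is a normalized newform of level $p$ or $p^2$ with character modulo $p$, together with the forms $f_0(\tau)$ when the level is $p$. These are orthogonal, except that the two forms attached to one $f_0$ meet at an angle with cosine at most $p^{-1/2}$. For $f_0(\tau/p)$, Deligne's bound makes the left side of \eqref{eq:cusp} $\lesssim Dp^2$, and the right side is $\gtrsim Dp^2$ by Hoffstein--Lockhart \cite{HL}. For $f_0(\tau)$ the same holds with $D$ in place of $Dp^2$.
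\end{proof}

\begin{lemma}\label{lem:norm}
If $h(x)\ge p$, then $|x|^2\asymp h(x)$. If $Q$ is a small CM point, then $|Q|^2\to\infty$.
\end{lemma}
\begin{proof}
The bundle $\Theta$ is $G$-invariant of degree $2g$, and its height vanishes at the cusps. Let $\nu_v$ be the probability measure on the $j$-line obtained from its curvature. With $t=j(x)$, it follows that
\[|x|^2=\frac{2g}D\sum_vI_v,\qquad I_v=\int\log|t-z|_v\,d\nu_v(z).\]
For $v\nmid p\infty$ we have $I_v=\log^+|t|_v$.

For $v\mid p$, the curvature of $\Theta/2g$ is the canonical measure of \cite{Zha93}. It is supported on the skeleton. It gives a vertex of genus $g'$ the mass $g'/g$, and an edge mass at most $1/g$. So each residue disc has $\nu_v$-mass $O(1/p)$, and $I_v=\log^+|t|_v+O(p^{-1}\log p)$.

Let $v\mid\infty$. The Bergman density $y^2\sum_f|f|^2$ is $O(1)$ on the standard fundamental domain. This follows from the mean value inequality for $y\le p$, and from the maximum principle in $q^{1/p}$ for $y\ge p$. So $\nu_v$ is at most a constant times the hyperbolic measure, and
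\[I_v=\log^+|t|+\int\log^+|z|\,d\nu_v+O(\log\log(3+|t|)).\]
The integral here is $\lesssim1$ by the proof of Lemma \ref{lem:noise}, which gives the first claim. Over compact subsets of the affine $j$-line the injectivity radius tends to infinity, so there the Bergman density is at most $1/4\pi+o(1)$. Since $g\sim V/4\pi$, the measure $\nu_v$ converges to the hyperbolic probability measure. The function $\log^+|z|$ is not integrable for that measure, which gives the second claim.
\end{proof}

\begin{lemma}\label{lem:trace}
Let $Q$ be a small CM point and let $S\le\cG$ be a subgroup with $|S|\lesssim1$. Then $\sum_{s\in S}\pair{Q,sQ}\ge1$ for large $p$.
\end{lemma}
\begin{proof}
By \eqref{eq:green} and Lemma \ref{lem:norm}, it suffices to show that $\sum_s\sum_vG_v(Q,sQ)\le O(1)$. Here $s\ne1$ runs over the elements of $S$ for which $sQ$ is on the component of $Q$.

Let $v\nmid p\infty$, and suppose that $Q$ and $sQ$ have the same reduction. The two resulting actions of $\sqrt\Delta$ agree on the $p$-torsion, and their difference has degree at most $4|\Delta|<p^2$. So they are equal. Where $\cO$ is maximal, an elliptic curve with $\cO$-action lifts uniquely, and this would give $Q=sQ$. What remains is $v\mid2$ with $\Delta\in\{-12,-16\}$, where $\cG=A$. In this case take $z$ in the sheet of Lemma \ref{lem:discs} through $Q$, with $|j(z)-j(Q)|_v\gg1$. Then
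\[\sum_{\gamma\ne1}G_v(Q,\gamma Q)=\sum_{\gamma\ne1}G_v(z,\gamma Q)\le-\log|j(z)-j(Q)|_v=O(1).\]

Let $v\mid\infty$. At any lifts of $Q$ and $sQ$ to $\mathbb H$, the element $\sqrt\Delta$ acts by distinct integer matrices $M\equiv M'\pmod p$. If $\rho$ is the distance between the lifts, then $2|\Delta|(\cosh\rho-1)=-\det(M-M')\ge p^2$. For $\rho\ge1$ the heat kernel of $\mathbb H$ is $O(e^{Ct-2\rho})$. Summing over the lifts gives $H_t(Q,sQ)\lesssim e^{Ct}p^{-2}$. Splitting \eqref{eq:heat} at $t=C^{-1}\log p$, we get $G_v(Q,sQ)\le p^{-c}$ with $c>0$ absolute.

Let $v\mid p$. Two non-commuting endomorphisms of degree $\lesssim1$ generate an order of discriminant $\lesssim1$, and such an order cannot act on an elliptic curve in characteristic $p$ (compare \cite{GZ}). By uniqueness of lifting, distinct conjugates of $j(Q)$ are therefore incongruent to each other, to $0$ and to $1728$. An automorphism of an open disc of finite order prime to $p$ has a fixed point, and the fixed points of $G$ lie over $0,1728,\infty$. Hence $Q$ and $sQ$ lie in different components of the complement of the skeleton. If $\xi$ is the retraction of $Q$, then $G_v(Q,sQ)\le G_v(\xi,\xi)$. The stabilizer of $\xi$ has order $\gg p^2$, and $\sum_\gamma G_v(\xi,\gamma\xi)\ll\log p$. By Lemma \ref{lem:mumford}, $G_v(\xi,\xi)\ll p^{-2}\log p$.
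\end{proof}

\section{Correspondences on $X(p)$}\label{sec:hecke}

\begin{lemma}\label{lem:gram}
Put $\mathcal N(u)=p^{-1/4}|u|_2+p^{-1}|u|_1$. If $u$ and $w$ are supported on $k\le p^4$, then
\[\Big|(T_u,T_w)-\sum_ku(k)w(k)\psi(k)\Big|\lesssim\mathcal N(u)\mathcal N(w).\]
\end{lemma}
\begin{proof}
We count the fixed points of $T_m$ for $1<m\le p^8$. A non-cuspidal fixed point comes from an endomorphism of degree $m$ that is scalar on the $p$-torsion, and each branch meets the diagonal transversally. The trace $t$ of the endomorphism satisfies $t^2<4m$ and $p^2\mid4m-t^2$. This forces $m\ge p^2/4$ and leaves $O(1+\sqrt m/p^2)$ values of $t$. For each of them, the class number bound gives $\lesssim\sqrt m/p$ curves, each with $O(D)$ level structures. The total is $\lesssim pm$.

At each of the $O(p^2)$ cusps, the Tate curve shows that the multiplicity is at most $\sum\min(e,e')$, summed over $ee'=m$ with $e\equiv e'\pmod p$. If $e\ne e'$, then $\min(e,e')\le m/p$. The Lefschetz formula now gives
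\[|(T_m,1)|\lesssim p^{-2}m+p^{-1}\sqrt m\cdot1_{m=\square}.\]
Write $T_kT_{k'}=\sum c_mT_m$. Here $m=kk'/e^2$ with $e\mid(k,k')$, and $0\le c_m\le\psi(e)$, and $c_1=\psi(k)1_{k=k'}$. Therefore
\[|(T_k,T_{k'})-\psi(k)1_{k=k'}|\lesssim p^{-2}kk'+p^{-1}\sqrt{kk'}\cdot1_{kk'=\square}.\]
For a class $c\in\Q^\times/\Q^{\times2}$ put $u_c=\sum_{k\in c}|u(k)|\sqrt k$. Each class contains at most $\sqrt p$ integers $k\le p$. Splitting the sum at $k=p$ gives $(\sum_cu_c^2)^{1/2}\le p^{1/4}|u|_2+p^{-1/2}|u|_1$. The lemma follows by Cauchy--Schwarz.
\end{proof}

The next lemma concerns geometric classes only.

\begin{lemma}\label{lem:nef}
Suppose that $\|T\|\le1$, $ab\ge p^{3.1}$ and $b\ge p^{2.1}$, and that $(T,T_k)\le b\psi(k)/4g$ for all $k\le p^2$. Then $L_0=\frac a2F_1+\frac b2F_2-\cP_T$ is nef on $X_1\times X_2$.
\end{lemma}
\begin{proof}
The class $L_0$ is positive on fibers. Let $Z$ be a reduced curve containing no fiber, with degrees $d_i=Z\cdot F_i$ and induced homomorphism $T_Z$ of Jacobians. Extend the inner product to all such homomorphisms by $g^{-1}\mathrm{Re}\tr(T^*T')$. Then
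\[L_0\cdot Z=\tfrac12(ad_1+bd_2)-2g(T,T_Z),\qquad Z^2=2d_1d_2-2g\|T_Z\|^2.\]
Adjunction and the Riemann--Hurwitz formula give $Z^2\ge-(2g-2)\min(d_1,d_2)$, so
\begin{equation}\label{eq:adj}
g\|T_Z\|^2\le d_1d_2+g\min(d_1,d_2).
\end{equation}
A \emph{Hecke curve} is the image of the graph of a primitive integer matrix of determinant $m>0$.

\emph{Hecke curves.} Since $L_0$ is invariant under the diagonal action of $G$, we may take $Z$ to be the union of a $G$-orbit of Hecke curves. Then $d_1=d_2$. If $d_1\ge p^2/3$, then \eqref{eq:adj} gives $2g\|T_Z\|\le bd_1/2$, as required. Suppose that $d_1<p^2/3$. If $p\mid m$, each Hecke curve has degree at least $p$ and determines a line in $\F_p^2$, so $d_1\ge p(p+1)$. Thus $p\nmid m$, and the curves have the form $\gamma\circ T_m$ with $\gamma\in\PGL_2(\F_p)$. The group $G$ acts on $\gamma$ by conjugation, and non-trivial classes have at least $p(p-1)/2$ elements. So $Z=T_m$, and the hypothesis applies.

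\emph{Other curves.} Since $L_0$ is defined over $k_0$, we may take $Z$ to be irreducible over $k_0$, with components that are not Hecke curves. As $ab\ge p^{3.1}$, it suffices to prove that $g\|T_Z\|^2\lesssim d_1d_2$. By \eqref{eq:adj} we may assume that $d_1,d_2\le g$.

Each projection of a component of $Z$ determines a subgroup of $\Gamma(p)$ of index at most $g$. By strong approximation, this subgroup is dense in $\SL_2(\Z_\ell)$ for all but $O(\log p)$ primes $\ell$. So there is a prime $\ell\lesssim1$ such that, for both $S=T_{\ell^2}$ and $S=T_{\ell^4}$, the supports of $S\circ Z$ and $Z\circ S$ are irreducible over $k_0$.

These two supports are distinct. Indeed, let $\Sigma$ be the finite set of non-cuspidal points of $X_1$ over which some branch of $Z$ is ramified or meets a cusp of $X_2$. Away from the cusps, $S$ is locally a union of graphs of biholomorphisms. So the corresponding sets for $S\circ Z$ and $Z\circ S$ are $\Sigma$ and $S(\Sigma)$. If the supports were equal, $\Sigma$ would be stable under $S$, and hence empty. The same would hold for the other projection. Each component of $Z$ would then be \'etale over both open modular curves. It would come from the commensurator of $\Gamma(p)$, so it would be a Hecke curve.

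Next, $T_Z$ commutes with $S$. Indeed, $T_Z$ is defined over $k_0$. If the Galois representations of two newforms have a common constituent on $\Gal_{k_0}$, then the newforms agree up to the quadratic twist by $k_0$, and so they have the same eigenvalue for $S$. Therefore
\[0\le(S\circ Z)\cdot(Z\circ S)=2(\deg S)^2d_1d_2-2g\|ST_Z\|^2.\]
Finally, $T_{\ell^2}^2=T_{\ell^4}+(\ell-1)T_{\ell^2}+\ell(\ell+1)$. So on each newform one of the two operators $S$ has an eigenvalue of absolute value at least $1$. Adding the two inequalities gives $g\|T_Z\|^2\ll\ell^8d_1d_2$.
\end{proof}

\section{A two-point inequality}\label{sec:vojta}

Let $L$ be an adelic $\Q$-line bundle on $X_1\times X_2$ that is geometrically ample. Let $e^{-\sigma_1}\le e^{-\sigma_2}\le\cdots$ be the successive minima of $H^0(nL)$ for the sup norms, and put
\[\widehat\chi(L)=\limsup_n\,6n^{-3}\sum_i\sigma_i.\]
Write $L+c$ for $L$ with its archimedean norms multiplied by $e^{-c}$. The section ring is finitely generated, so $\sigma_i\ge-O_L(n)$. By Minkowski's theorems, the arithmetic volume satisfies $\vol(L+c)=\widehat\chi(L)+3c\deg L$ for large $c$.

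\begin{lemma}\label{lem:volume}
Let $L=aF_1+bF_2-\cP_T$ be geometrically ample, with $a,b>0$. Then all $\sigma_i\le0$, and $L^3\le\widehat\chi(L)\le0$.
\end{lemma}
\begin{proof}
The bundle $nL-\sigma_1$ is effective and the $F_i$ are nef. By \eqref{eq:int}, $0\le(nL-\sigma_1)F_1F_2=-\sigma_1$.

It remains to prove that $L^3\le\widehat\chi(L)$. Both sides are continuous in the metric. So we may replace $F_2$ by the pullback of $(1-\eta)F+\eta\Theta/2g$, with $\eta>0$ small. Let $H$ be the pullback from $X_1$ of a large multiple of $\Theta_T$. Then $B=L+H$ is nef: it is a non-negative combination of the original $F_i$, plus the pullback of a semidefinite quadratic form on a product of Jacobians. Approximating again, we may assume that $B$ and $H$ are nef hermitian bundles on a model, with $H$ pulled back from a model of $X_1$.

Put $L_\tau=B-\tau H+c$ for $0\le\tau\le1$. These bundles are big when $c$ is large. Chen's theorem \cite{Che} states that
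\[\frac d{d\tau}\vol(L_\tau)=-3\sup M^2H,\]
where $M$ runs over nef bundles on birational models such that $E=L_\tau-M$ is pseudo-effective. We have
\[L_\tau^2H-M^2H=E(M+B)H+E(c-\tau H)H.\]
The first term is non-negative. By the projection formula, the second equals $e(c\deg H-\tau H^2)$. Here $e\ge0$ is the degree of $E$ on the generic fiber over $X_1$, and $\deg H$ and $H^2$ are computed on $X_1$. So the second term is also non-negative for large $c$.

Thus $\vol(L_\tau)-L_\tau^3$ is non-decreasing. It vanishes at $\tau=0$, because $B+c$ is nef. Hence $\vol(L+c)\ge(L+c)^3=L^3+3c\deg L$.
\end{proof}

\begin{proposition}\label{prop:vojta}
There is an absolute constant $c>0$ such that the following holds for large $p$. Let $x,y\in X(\Qbar)$ have $j$-invariants different from $0,1728,\infty$. Let
\[H_1\ge h(x)+\log p,\qquad H_2\ge h(y)+\log p,\qquad\lambda\ge p^{0.1},\qquad b'\ge b\ge p^{2.1},\]
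and put $a=c\lambda D/H_1$. Assume that
\[ab\ge p^{3.1},\qquad\frac\lambda{H_2}\le b\le\frac{c\lambda D}{H_2},\qquad p^{0.001}(a+b')\le\frac{D\lambda^3}{H_1H_2}.\]
Then $\beta(x,y)=\lambda(R+T_u)$, where $u$ is supported on $k\le p^2$ and
\[\|R\|\le1,\qquad|u^+|_1\ll D/b,\qquad|u^-|_1\ll D/b'.\]
\end{proposition}
\begin{proof}
Let $x\in X_1$ and $y\in X_2$. We work in the span of the $T_k$ that map $X_1$ to $X_2$, which contains $\beta(x,y)$. Consider the convex body defined by
\[\|T\|\le1,\qquad-\frac{b'\psi(k)}{4g}\le(T,T_k)\le\frac{b\psi(k)}{4g}\quad(k\le p^2).\]
Its polar is the convex hull of the unit ball and the points $4gT_k/(b\psi(k))$ and $-4gT_k/(b'\psi(k))$. So it suffices to prove that $\pair{Tx,y}\le\lambda$ on this body. Suppose that $\pair{Tx,y}>\lambda$. After a small perturbation, $T$ and all the parameters are rational.

\emph{Step 1: a lower bound for $\widehat\chi$.} By Lemma \ref{lem:nef}, both $L=aF_1+bF_2-\cP_T$ and $L'=aF_1+b'F_2+\cP_T$ are geometrically ample. The terms $\cP_T^3$ cancel in $L^3+L'^3$, and $L'^3\le0$ by Lemma \ref{lem:volume}. So \eqref{eq:int} and Lemma \ref{lem:noise} give
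\begin{equation}\label{eq:lower}
-\widehat\chi(L)\le-L^3-L'^3\lesssim a+b'.
\end{equation}

\emph{Step 2: small sections vanish.} Put $i_1=a/4D$ and $i_2=c\lambda/H_2$. Let $s$ be a section of $nL$ of sup norm at most $1$ at the finite places, and at most $e^{n\lambda/2}$ at the infinite places. Expand $s$ at $(x,y)$ in the parameters $j-j(x)$ and $j-j(y)$. We claim that its coefficients of bidegree $(e_1,e_2)$ vanish whenever $e_1<ni_1$ and $e_2<ni_2$.

If not, take a non-zero coefficient whose bidegree is minimal in this range. It is a well-defined vector in the fiber of $nL$. We estimate it by Cauchy's inequality on a product of two discs. At finite places we use the discs of Lemma \ref{lem:discs}. At infinite places we use the radii $p^{-2}\min(1,|t|,|t-1728|)$, for $t=j(x)$ and $t=j(y)$. The sums $\sum_v\log(1/\text{radius})$ are $O(H_1)$ and $O(H_2)$.

At a finite place, $L$ has a frame of constant norm on the product. This is clear for the $F_i$. It holds for $\cP_T$ because a polydisc maps into a translate of the formal identity component of the semi-abelian model, where canonical metrics are formal.

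At an infinite place, the weights of $aF_1+bF_2$ vary by $O((a+b)/D)$. By the Schwarz--Pick lemma the discs have hyperbolic diameter $O(p^{-2})$. The Bergman density is bounded, so their images in the Jacobians also have diameter $O(p^{-2})$. The operator norm of $T$ is $O(p)$, so $\cP_T$ has a frame whose log-norm is $O(1)$.

The height of $(x,y)$ for $L$ is at most $(aH_1+bH_2)/D-\lambda\le(2c-1)\lambda$. The product formula now gives
\[0\le\frac\lambda2+(2c-1)\lambda+O\Big(i_1H_1+i_2H_2+\frac{a+b}D+1\Big)=-\frac\lambda2+O(c\lambda+1).\]
This is false when $c$ is small, which proves the claim. Since $T$ commutes with $G$, the claim holds at all $D$ points $(\gamma x,\gamma y)$ with $\gamma\in G$.

\emph{Step 3: the conditions are independent.} The points $\gamma x$ are distinct. The divisor $Z=\sum_\gamma\{\gamma x\}\times X_2$ has class $DF_1$, so $L-i_1Z$ is ample by Lemma \ref{lem:nef}. By Serre vanishing, $H^0(nL)$ surjects onto the sections of $nL$ on $ni_1Z$ for large divisible $n$. On each thickened fiber, $nL$ is filtered by line bundles of degree $nb$ on $X_2$. Since $i_2\le b/2$, these separate jets of order $ni_2$.

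So Step 2 imposes $Di_1i_2n^2$ independent conditions, and at least that many of the $\sigma_i$ are less than $-n\lambda/2$. The others are non-positive. Hence
\[-\widehat\chi(L)\ge3\lambda Di_1i_2\gg\frac{D\lambda^3}{H_1H_2},\]
which contradicts \eqref{eq:lower}.
\end{proof}

\section{Orthogonality of points of large height}\label{sec:orth}

In this section $\kappa=p^{-0.51}$, and $A$ is the group attached to a small CM point $Q$. We use freely that a $k$-isogeny multiplies $h+1$ by at most a constant, up to an additive term $O(\log k)$.

\subsection{Two non-CM points}
Let $x,y$ be non-CM points. There is at most one $k$ with $y\in T_kx$. Put $U(x,y)=T_k/\psi(k)$ if there is one, and $U(x,y)=0$ otherwise.

\begin{proposition}\label{prop:PP}
Let $x,y\in X(\Qbar)$ be non-CM points with $h(x)=h(y)=h\ge p^{1.33}$. Then
\[\sum_{\alpha\in A}\big\|\beta(x,\alpha y)-|y|^2U(x,\alpha y)\big\|^2\lesssim p^{-0.02}h^2.\]
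\end{proposition}
\begin{proof}
For any two non-CM points of height $O(h)$, apply Proposition \ref{prop:vojta} with $H_1=H_2\asymp h$, $\lambda=\kappa h$, $b=p^{2.48}$ and $b'=p^{2.79}$. Here $a\asymp p^{2.49}$ and $D\lambda^3/H_1H_2\gg p^{2.8}$. For $B=\beta/h$ we obtain
\begin{equation}\label{eq:PP}
B=R+T_u,\qquad\|R\|\le\kappa,\qquad|u^+|_1\ll p^{0.01},\qquad|u^-|_1\ll p^{-0.3}.
\end{equation}
By Lemma \ref{lem:mumford}, $(B,T_k)\le O(\psi(k)/D)$ for $k\le p^2$, unless the pair lies on $T_k$. In that case $(B,T_k)\le O(1)$. Put $B_\alpha=\beta(x,\alpha y)/h$.

\emph{Terms with $U(x,\alpha y)=0$.} Take the inner product of \eqref{eq:PP} with $B_\alpha$. For $k>p^{0.42}$ use $|(B_\alpha,T_k)|\lesssim\sqrt k\,\|B_\alpha\|$. This gives
\begin{equation}\label{eq:PP2}
\|B_\alpha\|^2\lesssim\kappa\|B_\alpha\|+p^{-2.9}+p^{-0.3}\sum_{k\le p^{0.42}}\frac{|(B_\alpha,T_k)|}k.
\end{equation}
By Lemmas \ref{lem:mumford} and \ref{lem:norm}, the sums $\tilde x=\sum_\alpha\alpha x$ and $\tilde y=\sum_\alpha\alpha y$ have squared norm $O(ph)$. So $\sum_\alpha(B_\alpha,T_k)=\pair{T_k\tilde x,\tilde y}/(|A|h)$ has absolute value $\lesssim\sqrt k$. At most one $\alpha$ has $U(x,\alpha y)\ne0$, so the positive terms of this sum total $O(1)$. Hence $\sum_\alpha|(B_\alpha,T_k)|\lesssim\sqrt k$. Summing \eqref{eq:PP2}, we find that these terms contribute $\sum\|B_\alpha\|^2\lesssim p\kappa^2+p^{-0.09}\ll p^{-0.02}$.

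\emph{The remaining term.} Consider any pair in \eqref{eq:PP} that lies on some $T_k$. Put $t=u^+(k)$, and write $B-tT_k=R+T_w$. Then
\[\|B-tT_k\|^2=(B-tT_k,R)+(B,T_w)-t(T_k,T_w).\]
Since $\|B\|\ll p^{0.01}$, the middle term is at most $O(p^{-0.29})$. By Lemma \ref{lem:gram}, the last is $O(p^{-0.4})$. Thus
\begin{equation}\label{eq:PP3}
\|B-tT_k\|\ll p^{-0.14},\qquad0\le t\psi(k)\ll p^{0.01}.
\end{equation}
If $k>1$, then \eqref{eq:PP3} and Lemma \ref{lem:gram} give $|(B,1)|\ll p^{-0.14}$. In other words, two distinct points of height $O(h)$ that are related by some $T_k$ have pairing $O(p^{-0.14}h)$.

Now let $\alpha y\in T_kx$. If $k>p^{0.1}$, then both $tT_k$ and $T_k/\psi(k)$ have norm $\lesssim p^{-0.04}$, and we are done. Otherwise, apply the previous paragraph to $\alpha y$ and each other point of $T_kx$. This gives $(B_\alpha,T_k)=|y|^2/h+O(p^{-0.14}\psi(k))$. By \eqref{eq:PP3} and Lemma \ref{lem:gram}, $t=|y|^2/(h\psi(k))+O(p^{-0.14})$. Hence $\|B_\alpha-h^{-1}|y|^2U(x,\alpha y)\|\lesssim p^{-0.09}$.
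\end{proof}

\subsection{A non-CM point and a CM point}

\begin{theorem}\label{thm:orth}
Let $Q$ be a small CM point, and let $x\in X(\Qbar)$ be a non-CM point with $h=h(x)\ge p^{1.33}$. Then
\[\sum_{\alpha\in A}\|\beta(x,\alpha Q)\|^2\ll p^{-0.005}h.\]
\end{theorem}

Proposition \ref{prop:vojta} leaves open the possibility that $x$ meets a few Hecke translates of $Q$ with very large multiplicity. We use the endomorphisms of $Q$ to show that it would then meet too many of them.

\begin{proof}
Put
\[B_\alpha=\frac{\beta(x,\alpha Q)}{\sqrt h},\qquad I_\alpha(k)=-(B_\alpha,T_k),\qquad M=\frac{p^{1.55}}{\sqrt h}\le p^{0.885},\qquad\mu_0=\frac1{M\sqrt p}.\]
If $z$ is joined to $Q$ by an isogeny of degree at most $p^4$, then Lemma \ref{lem:mumford} gives
\begin{equation}\label{eq:one-sided}
\pair{x,z}/\sqrt h\le O(p^{-0.95}\mu_0).
\end{equation}
In particular, $I_\alpha(k)\ge-O(p^{-0.95}\mu_0\psi(k))$.

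\emph{Step 1: two decompositions.} We use Proposition \ref{prop:vojta} twice, with $H_1=2h$, $H_2\lesssim1$ and $b=p^{1.45}\sqrt h\asymp D/M$.

First take $\lambda=p^{-0.2}\sqrt h$ and $b'=\max(b,p^3)$, so that $D\lambda^3/H_1H_2\gtrsim p^{2.4}\sqrt h$. Take the inner product of the resulting decomposition with $B_\alpha$, and use \eqref{eq:one-sided} for $u^+$. This gives $\|B_\alpha\|^2\ll p^{-0.2}\|B_\alpha\|+p^{-1.65}$, so $\|B_\alpha\|\ll p^{-0.2}$.

Next take $\lambda=\kappa\sqrt h$ and $b'=b$, so that $a\le b$ and $D\lambda^3/H_1H_2\gtrsim p^{1.47}\sqrt h$. This gives
\begin{equation}\label{eq:PQ}
B_\alpha=R_\alpha+T_{u_\alpha},\qquad\|R_\alpha\|\le\kappa,\qquad|u_\alpha|_1\ll\kappa M.
\end{equation}
By Lemma \ref{lem:gram}, $|u_\alpha|_2\ll\|B_\alpha\|+\kappa$. Hence $\mathcal N(u_\alpha)\ll p^{-0.45}$.

\emph{Step 2: few $I_\alpha(k)$ reach the level $\mu_0$.} Fix $\alpha$. Let $w$ be the indicator function of the set of $k\le p^4$ with $I_\alpha(k)\ge\mu_0\psi(k)$, and put $W_\alpha=|w|_1=|w|_2^2$. By \eqref{eq:PQ} and Lemma \ref{lem:gram},
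\[\mu_0W_\alpha\le-(B_\alpha,T_w)\lesssim\kappa\sqrt{W_\alpha}+\kappa M+p^{-1.45}W_\alpha.\]
Since $\mu_0\ge p^{-1.385}$, the last term can be dropped. It follows that $\mu_0^2W_\alpha\lesssim\kappa^2+\mu_0\kappa M\ll p^{-1.01}$, and so
\begin{equation}\label{eq:level}
\mu_0^2\sum_\alpha W_\alpha\lesssim p^{-0.01}.
\end{equation}

\emph{Step 3: higher levels.} Let $p^{0.005}\mu_0\le\mu\le1$. Let $W(\mu)$ be the sum of $\psi(k)$ over the pairs $(\alpha,k)$ with $k\le p^2$ and $I_\alpha(k)\ge\mu\psi(k)$. Put $Y=\mu/(4\mu_0\log p)$, so that $p^{0.004}\le Y\le p^{1.4}$.

Fix such a pair. By inclusion--exclusion, there are $\gtrsim Y$ elements $\theta\in\cO$ that are divisible by no integer greater than $1$ and whose norm $m$ lies in $[Y,2Y]$ and is prime to $kp$. For each of them, the divisor $T_mQ$ contains the point $[\theta]Q$, where $[\theta]\in A$. Since $T_{km}=T_kT_m$, we can apply \eqref{eq:one-sided} to the remaining points and get
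\[I_{\alpha[\theta]^{-1}}(km)\ge I_\alpha(k)-O(p^{-0.95}\mu_0\psi(km))\ge\mu_0\psi(km).\]
Here we used $\psi(m)\le m\log p\le\mu/2\mu_0$. By the divisor bound, the fibers of the map $(\alpha,k,\theta)\mapsto(\alpha[\theta]^{-1},km)$ have size $\lesssim1$. Hence $Y^2W(\mu)\lesssim\sum_\alpha W_\alpha$, and \eqref{eq:level} gives $\mu^2W(\mu)\lesssim p^{-0.01}$.

Call $(\alpha,k)$ \emph{large} if $k\le p^2$ and $|I_\alpha(k)|>p^{0.005}\mu_0\psi(k)$. For a large pair we have $0<I_\alpha(k)\le\psi(k)$. Summing over dyadic values of $\mu$, we obtain
\[\sum_{\text{large}}\frac{I_\alpha(k)^2}{\psi(k)}\lesssim p^{-0.01}.\]

\emph{Step 4: conclusion.} Put $\mathcal E=\sum_\alpha\|B_\alpha\|^2$. By \eqref{eq:PQ},
\[\mathcal E\ll p\kappa^2+\sum_{\alpha,k}|u_\alpha(k)I_\alpha(k)|.\]
The pairs that are not large contribute $O(p^{0.005}\mu_0\cdot p\kappa M)=O(p^{-0.005})$. By Cauchy--Schwarz, the large pairs contribute $\lesssim(\mathcal E+p\kappa^2)^{1/2}p^{-0.005}$. Thus $\mathcal E\ll p^{-0.005}$.
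\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Suppose that the theorem is false. Then there is a sequence of congruences $E[p]\simeq E_0[p]$, with $E$ non-CM, such that $p\to\infty$ and $d\lesssim1$.

\subsection{Reductions}
The order $\End(E_0)$ has class number at most $d$, so by Siegel's theorem its discriminant is $\lesssim1$. Replace $K$ by an extension of bounded degree, and $E_0$ by a curve related to it by an isogeny of degree prime to $p$. We may then assume that $K\supset K_0$ and that $\End(E_0)=\cO$ as in Section \ref{sub:cm}.

Following Elkies \cite{Elk}, we also move $E$ to the center of its isogeny class. Let $\Gamma\le\Gal_\Q$ be the stabilizer of the geometric isogeny class of $E$. For $\ell\ne p$ it acts on the $\ell$-isogeny tree, and the orbit of the vertex $[E]$ is finite. The center of this orbit is a vertex or an edge, and it is $[E]$ for almost all $\ell$. The group $\Gal_K$ fixes the path from $[E]$ to the center. After a $K$-isogeny of degree prime to $p$, we may therefore assume that $[E]$ is the center, or an end of it, for every $\ell\ne p$.

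Recording which central edges are flipped gives a homomorphism $\Gamma\to\bigoplus_{\ell\ne p}\Z/2\Z$ that is trivial on $\Gal_K$. Its image has order $2^r\le d$. Choose a set $\mathcal L$ of $r$ primes whose coordinates separate the elements of the image.

\subsection{A lower bound for the height}

\begin{lemma}
We have $h:=h(j(E))\ge p^{1.33}$.
\end{lemma}
\begin{proof}
We use the period theorem of Gaudron and R\'emond \cite[Th\'eor\`eme 1.3]{GR}. For a polarized abelian threefold $(B,L)$ over $K$, and a period $\omega$ tangent to no proper abelian subvariety, it states that
\[(\deg_LB)^{1/3}\ll d\,\|\omega\|_L^2\max\big(1,h_F(B),\log(d\|\omega\|_L^2)\big).\]
Fix a complex embedding. Let $\omega_1,\omega_2$ be a reduced basis of the periods of $E$, and put $y=\lceil\mathrm{Im}(\omega_2/\omega_1)\rceil$. Let $\omega_0$ be a shortest period of $E_0$. It generates an $\cO$-submodule of index $\lesssim1$ in the period lattice, so it generates $E_0[p]$ over $\cO/p$. Give $E\times E\times E_0=\C^3/\Lambda$ the product polarization with multiplicities $(y^2,1,y)$. Its degree is $\asymp y^3$, and $\omega=(\omega_1,\omega_2,\omega_0)$ has squared norm $O(y)$.

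The congruence makes $\Lambda/p\Lambda$ an $\cO/p$-module on which $\Gal_K$ acts by scalars. So the submodule generated by $\omega$ is Galois stable, and it has order $p^2$. Let $\Lambda'\subset\Lambda$ be its preimage, which has index $p^4$. Then $B=\C^3/\Lambda'$ is defined over $K$, and $h_F(B)\lesssim h+1$. The pulled-back polarization has degree $\asymp p^4y^3$. Since $E$ is non-CM, $\omega$ is tangent to no proper abelian subvariety. Hence $p^{4/3}\lesssim h+1$.
\end{proof}

\subsection{The twisted trace}
Choose level structures that correspond under the congruence. They give a non-CM point $P=(E,\phi)$ and a small CM point $Q=(E_0,\phi_0)$. Let $H_0=K_0(j(E_0))\subset K$, and define $\rho\colon\Gal_{H_0}\to A$ by $\sigma Q=\rho(\sigma)Q$. Then $x\mapsto\rho(\sigma)^{-1}\sigma x$ is an action of $\Gal_{H_0}$ on $X(\Qbar)$, in which $\Gal_K$ fixes $P$.

Let $Z$ be the sum of the points in the orbit of $P$ under this action. It is a divisor of degree $\lesssim1$. We have $\sigma Z=\rho(\sigma)Z$ for $\sigma\in\Gal_{H_0}$. So $\Gal_{K_0}$ acts on the conjugates of $Z$ through $\cG$, and on them the Galois action of $A$ is again its geometric action. Two conjugates of $Z$ are equal or disjoint. Since $A$ acts freely on non-CM points, the stabilizer $S$ of $Z$ in $\cG$ has order $\lesssim1$.

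For $\pi\in\Pi$ and a character $\chi$ of $\cG$, let $Z_{\pi,\chi}$ and $Q_{\pi,\chi}$ be the corresponding components in $J(\Qbar)\otimes\C$. We extend $\pair{\ ,\ }$ to a hermitian form.

\begin{lemma}\label{lem:GZ}
We have $\sum_{\pi,\chi}|Q_{\pi,\chi}|^4\lesssim p^{-3}$.
\end{lemma}
\begin{proof}
Sum the Gross--Zagier formula of Yuan, Zhang and Zhang \cite[Theorem 1.2]{YZZ} over an orthonormal basis of $V_\pi$. Up to an absolute constant, it gives
\[|Q_{\pi,\chi}|^2=\frac{L'(1/2,\pi,\chi)}{D\,L(1,\eta)^2L(1,\pi,\mathrm{ad})}\prod_v\alpha_v.\]
Here $\eta$ is the quadratic character of $K_0$. The factor $\alpha_v$ is a normalized integral of a matrix coefficient of $\pi_v$ against $\chi_v$ over $K_{0,v}^\times/\Q_v^\times$; at $p$ it is summed over the basis.

We have $\alpha_v=1$ for $v\nmid p\Delta\infty$. For $v\mid\Delta\infty$ the torus is compact, and $|\alpha_v|=O(1)$. At $p$ only one eigenspace of $A$ in $V_\pi$ contributes, and its dimension is at most $3$. If $p$ is inert, the torus is again compact. If $p$ splits, temperedness bounds the coefficient at valuation $n$ by $O(\min(1,(|n|+1)p^{1-|n|/2}))$; see \cite{CHH}. In both cases $|\alpha_p|=O(1)$. By \cite{HL} it follows that $|Q_{\pi,\chi}|^2\lesssim p^{-3}|L'(1/2,\pi,\chi)|$.

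This $L$-function has degree $4$ and is tamely ramified at $p$, so its conductor is $\lesssim p^4$. Its approximate functional equation therefore has length $\lesssim p^2$. The large sieve \cite[Theorem 2]{DI} for the normalized Hecke eigenvalues states that
\[\sum_\pi\Big|\sum_{m\le Y}c_m\lambda_\pi(m)\Big|^2\lesssim(p^2+Y)\sum_m|c_m|^2\qquad(Y\le p^3).\]
Hence $\sum_\pi|L'(1/2,\pi,\chi)|^2\lesssim p^2$ for each $\chi$. There are $\lesssim p$ characters $\chi$.
\end{proof}

Call $(\pi,\chi)$ \emph{good} if $\pi$ has no CM and $\chi|_A$ occurs at most once in $V_\pi$. There are $\lesssim\sqrt p$ CM forms in $\Pi$, and at most two characters of $A$ are repeated in each $V_\pi$. So there are $\lesssim p^2$ bad pairs. By Lemma \ref{lem:GZ} and Cauchy--Schwarz,
\begin{equation}\label{eq:bad}
\sum_{\text{bad}}|Q_{\pi,\chi}|^2\lesssim p^{-1/2}.
\end{equation}

The $\pi$-part of $J(\Qbar)\otimes\C$ is $V_\pi\otimes\mathcal M_\pi$. Here $\mathcal M_\pi$ is the group of $\Qbar$-points of the abelian variety attached to $\pi$, tensored with $\C$ over its Hecke ring. Kolyvagin's theorem, in the form proved by Nekov\'a\v r \cite[Theorem 3.2]{Nek}, states that if $\pi$ has no CM and $Q_{\pi,\chi}\ne0$, then the $\chi$-eigenspace of $\mathcal M_\pi$ has dimension one. For a good pair, $Z_{\pi,\chi}$ and $Q_{\pi,\chi}$ are therefore linearly dependent, so
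\begin{equation}\label{eq:rankone}
|\pair{Z_{\pi,\chi},Q_{\pi,\chi}}|^2=|Z_{\pi,\chi}|^2|Q_{\pi,\chi}|^2.
\end{equation}

\subsection{The contradiction}
Put $\Sigma=\sum_{s\in\cG}\|\beta(Z,sQ)\|^2$. The divisor $Z$ consists of $\lesssim1$ points of height $h$, and $[\cG:A]\lesssim1$. So Theorem \ref{thm:orth} gives
\begin{equation}\label{eq:upper}
\Sigma\lesssim p^{-0.005}h.
\end{equation}

Let $Q'$ be the sum of the good components of $Q$. By Parseval's identity on $\cG$ and \eqref{eq:rankone},
\[\Sigma\ge|\cG|\sum_{\text{good}}m_\pi^{-1}|Z_{\pi,\chi}|^2|Q_{\pi,\chi}|^2=\sum_{s\in\cG}\big(\beta(Z,sZ),\beta(Q',sQ')\big).\]
Similarly, $\sum_s\|\beta(Q',sQ')\|^2=|\cG|\sum_{\text{good}}m_\pi^{-1}|Q_{\pi,\chi}|^4\lesssim1$ by Lemma \ref{lem:GZ}.

Let $\Omega$ be the set of points occurring in the conjugates of $Z$. They all have N\'eron--Tate norm $|P|$. Extend $U$ to a $\cG$-invariant hermitian form on $\C^\Omega$, and write $U_\pi$ for its value at $\pi$. Let $z_\chi\in\C^\Omega$ be the $\chi$-component of the divisor $Z$. By Proposition \ref{prop:PP} and Cauchy--Schwarz, we may replace $\beta(Z,sZ)$ above by $|P|^2U(Z,sZ)$, with an error $\lesssim p^{-0.01}h$. Thus
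\begin{equation}\label{eq:main}
\Sigma\ge|P|^2|\cG|\sum_{\text{good}}U_\pi(z_\chi,z_\chi)|Q_{\pi,\chi}|^2-p^{-0.009}h.
\end{equation}

We claim that every eigenvalue of $U_\pi$ is at least $d^{-5}$. The matrix $U_\pi$ is block diagonal, with one block for each class of points of $\Omega$ related by the $T_k$. After conjugation, the points of a block come from distinct curves $E^\sigma$ with $\sigma\in\Gamma$. The block is the entrywise product of matrices $U_{\pi,\ell}$. An entry of $U_{\pi,\ell}$ is $1$ if the two points give the same vertex of the $\ell$-isogeny tree, and it is $t_\ell=T_\ell(\pi)/(\ell+1)$ otherwise.

Since $|t_\ell|\le2\sqrt2/3<17/18$, each $U_{\pi,\ell}$ is positive semidefinite with unit diagonal. The entrywise product over $\ell\in\mathcal L$ is a principal submatrix of $\bigotimes_{\ell\in\mathcal L}\left(\begin{smallmatrix}1&t_\ell\\t_\ell&1\end{smallmatrix}\right)$. Its eigenvalues are therefore at least $18^{-r}\ge d^{-5}$. By the Schur product theorem, the other factors do not decrease the least eigenvalue. This proves the claim.

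For the standard norm on $\C^\Omega$, the number $|\cG|\,\|z_\chi\|^2$ equals $|S|\deg Z$ if $\chi$ is trivial on $S$, and it is zero otherwise. Also, by Lemma \ref{lem:trace},
\[|S|\sum_{\pi,\ \chi|_S=1}|Q_{\pi,\chi}|^2=\sum_{s\in S}\pair{Q,sQ}\ge1.\]
By \eqref{eq:bad}, the bad pairs contribute $o(1)$ to the left side. Since $|P|^2\asymp h$ by Lemma \ref{lem:norm}, inequality \eqref{eq:main} gives $\Sigma\gtrsim h$. This contradicts \eqref{eq:upper}. \qed

\section{Proofs of Theorems \ref{thm:cartan} and \ref{thm:semistable}}\label{sec:cor}

Let $p$ be large in terms of $K$, and in particular unramified in $K$. We use two known facts. First, the projective image of inertia at a prime above $p$ contains an element of order $\gg p$. This is due to Serre; see the introduction of \cite{Maz77b}. Second, suppose that a character $\lambda$ is a constituent of $E[p]\otimes\overline\F_p$. By \cite[Theorem 1]{LV}, one of the following holds.
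\begin{enumerate}
\item There is a CM curve $E_0/K$, whose CM field lies in $K$, and a constituent $\lambda_0$ of $E_0[p]\otimes\overline\F_p$, such that $\lambda^{12}=\lambda_0^{12}$.
\item We have $\lambda^{12}=\chi_{\rm cyc}^6$.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:cartan}]
Let $E/K$ be non-CM, with mod $p$ image in a Cartan subgroup. In case (2) the projective image has order dividing $12$, which contradicts the first fact. In case (1) we have $\lambda=\lambda_0$ over an extension of $K$ of degree at most $12$. Both $E[p]$ and $E_0[p]$ are semisimple with determinant $\chi_{\rm cyc}$, so they are isomorphic over that extension. Theorem \ref{thm:main} now bounds $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:semistable}]
Suppose that $\rho_{E,p}$ is irreducible and not surjective. Its determinant is surjective, and the first fact excludes the exceptional subgroups. So the image lies in the normalizer of a Cartan subgroup. The resulting character of order at most $2$ is unramified at the primes where $E$ is semistable, including those above $p$ \cite[\S4.2, Lemme 2]{Ser72}. It therefore cuts out one of finitely many fields, which depend only on $K$ and $S$. Applying Theorem \ref{thm:cartan} to each of these fields bounds $p$.

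Now suppose that $E$ has a $p$-isogeny, with character $\lambda$. Since $E$ is semistable above $p$, the restriction of $\lambda$ to inertia there is $1$ or $\chi_{\rm cyc}$. This excludes case (2). In case (1), $K$ contains the Hilbert class field of the CM field. This proves the surjectivity statement.

Finally, let $m$ be the product of the primes up to $\max(5,C(K,S))$. The adelic image contains $\prod_{p\nmid m}\SL_2(\Z_p)$ by \cite[Chapter IV, \S3.4]{Ser68}. The level of the $m$-adic image is bounded in terms of $m$ and $[K:\Q]$ by \cite[Proposition 6.1]{BELOV}. Taking commutators, we see that the adelic image contains a subgroup of bounded index in $\SL_2(\widehat\Z)$. Its determinant has index at most $[K:\Q]$, so the adelic index is bounded.
\end{proof}

\end{document}
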